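\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_p}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\Si}{\Sigma^\infty}
\newcommand{\Sip}{\Sigma^\infty_+}

\begin{document}
\title[Homeomorphism Groups Are Not Homotopy Finite]
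{Homeomorphism Groups of Non-Simply Connected Manifolds of Dimension at Least Seven Are Not Homotopy Finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{homeomorphism group, pseudoisotopy, trace, algebraic K-theory of spaces, parametrized torsion}
\subjclass{Primary: 57S05; Secondary: 19D10, 19D55, 55Q51}

\begin{abstract}
Let $M$ be a compact connected topological manifold of dimension at least seven, with an arbitrary non-trivial fundamental group. We prove that the identity component of $\Homeo(M)$ is not weakly equivalent to a finite complex. The same holds for $\Diff(M)$ when $M$ is smooth. The reason is that, at every large prime $p$, these groups have $v_1$-periodic homotopy in degrees where a finite $H$-space has none. If $\pi_1M$ has infinitely many conjugacy classes of $p$-th powers, then infinitely many of their homotopy groups are infinitely generated. The classes are constructed in the given dimension and are detected by the circle-equivariant trace of their parametrized Whitehead torsion.
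\end{abstract}

\maketitle

\section{Introduction}

In low dimensions, the automorphism group of a manifold is often small up to homotopy. For a closed surface, or for $S^3$, its identity component is equivalent to a compact Lie group. In 1972, Antonelli, Burghelea, and Kahn \cite{ABK} and Lawson \cite{Law} exhibited manifolds of higher dimension for which the identity component of $\Diff(M)$ is not even dominated by a finite complex. This raises the question of whether the automorphism group of a high-dimensional closed manifold can ever be homotopy finite.

The classical approach is through pseudoisotopy. In Igusa's stable range \cite{Igu}, pseudoisotopy spaces are described by Waldhausen's algebraic $K$-theory of spaces \cite{WJR}. This leads, for example, to infinitely generated homotopy groups for tori \cite{Hat} and for non-positively curved manifolds \cite{FJ}. Beyond the stable range, there are infinitely generated homotopy groups for hyperbolic manifolds, solid tori, and certain products with a circle, by work of Budney and Gabai \cite{BG}, Bustamante and Randal-Williams \cite{BRW}, and Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LM}. Each of these results uses special features of $M$.

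There are also classes supported in a disc, which can be inserted into any smooth manifold. They include the periodic $2$-torsion of Crowley, Schick, and Steimle \cite{CSS} and the Pontryagin--Weiss classes of Krannich and Kupers \cite{KK}. The latter paper also gives a rational decomposition of spaces of homeomorphisms for a large class of manifolds. However, by the Alexander trick, a family supported in a disc is trivial in $\Homeo(M)$.

Two difficulties arise for a general $M$. First, the stable range contains only finitely many degrees. Second, a bundle with non-zero Whitehead torsion may still be trivial, because its torsion may be that of a family of self-homotopy equivalences of $M$, and little is known about such families.

Our tool is the trace $A(X)\to\Sip\Lambda X$ to the free loop space. Dorabia{\l}a and Johnson \cite{DJ} showed that its evaluation at the base point takes the $K$-theory transfer of a compact ANR fibration to the Becker--Gottlieb transfer, and Lind and Malkiewich \cite{LiM} extended this to all perfect fibrations. We use the information which that evaluation forgets, namely the circle action and the non-trivial components of $\Lambda X$.

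Throughout, $M$ is a compact connected topological manifold of dimension $d\geq7$, with fundamental group $\pi$. It may have boundary, and it need not be orientable or smoothable. We write $\cA$ for any one of $\Homeo(M)$ and $\Homeo_\partial(M)$ or, if $M$ is smooth, $\Diff(M)$ and $\Diff_\partial(M)$. Its identity component is $\cA_0$.

\begin{thm}\label{finite}
If $\pi\neq1$, then $\bigoplus_kH_k(\cA_0;\Z)$ is not finitely generated. In particular, $\cA_0$ is not weakly equivalent to a compact Lie group, or to any finitely dominated complex.
\end{thm}

\begin{thm}\label{infgen}
Suppose that, for some prime $p\geq d+7$, the $p$-th powers in $\pi$ lie in infinitely many conjugacy classes. Then $\pi_k\cA$ is infinitely generated for infinitely many $k$.
\end{thm}

The hypothesis of Theorem \ref{infgen} holds whenever $\pi$ has an undistorted element of infinite order, since translation length is a conjugacy invariant. This includes groups with positive first Betti number, infinite hyperbolic groups, and the simple groups of Burger and Mozes. In contrast, Bustamante, Krannich, and Kupers \cite{BKK}, extending work of Kupers \cite{Kup}, showed that all homotopy groups of $\Diff(M)$ are finitely generated when $M$ is closed of even dimension at least six and $\pi$ is finite. We make no claim about simply connected manifolds, or about dimensions four to six.

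Both theorems follow from Theorem \ref{main}, which produces $v_1$-periodic classes in $\pi_*(B\cA;\Z/p)$. The periodic homotopy of the sphere spectrum lies in degrees $0$ and $-1$ modulo $2p-2$. So the periodic torsion of self-homotopy equivalences of $M$ lies within about $d$ of a multiple of $2p-2$, whatever $\pi$ may be. The periodic homotopy of a finite $H$-space is confined in a similar way. For $p$ large this leaves a wide gap, and we construct bundles whose torsion lies in the gap.

These bundles come from $h$-cobordisms with $p$ pairs of handles arranged in a cycle. The idea of twisting attaching maps by elements of the homotopy groups of spheres goes back to Hatcher, Wagoner, and Waldhausen (see \cite{Hat}). The cyclic matrices are those used by Carlsson, Cohen, Goodwillie, and Hsiang \cite{CCGH} to study the $A$-theory of a suspension. What we need is that they can be realized in a dimension independent of $p$. We use no stability theorem, and no conjecture about $\pi$.

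Section 2 fixes notation, recalls the results we quote, and deduces the theorems from two propositions. Section 3 constructs the bundles, and Section 4 computes their torsion, which proves the first proposition. Section 5 proves the second by computing the trace of a cyclic matrix.

\section{Notation and Background}

Let $p$ be an odd prime and $q=2p-2$. We write $\Sph$ for the sphere spectrum, $\T$ for the circle group, and $C_p\subset\T$ for its subgroup of order $p$.

\subsection{Periodic Classes}\label{periodic}

Let $P^k=S^{k-1}\cup_pe^k$ and $\pi_k(X;\Z/p)=[P^k,X]$. For $k\geq2p+1$ there are Adams maps $v:P^{k+q}\to P^k$, compatible with suspension and inducing isomorphisms in complex $K$-theory \cite{Ada,CN}. For a pointed space or spectrum $X$, put
\[V_k(X)=\colim_s\,\pi_{k+sq}(X;\Z/p).\]
This $\F$-vector space depends only on $k$ modulo $q$, and fibrations give long exact sequences. We use two calculations.
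\begin{itemize}
\item[(V1)] (Miller \cite{Mil}) $V_k(\Sph)=0$ unless $k\equiv0,-1\pmod q$. The pinch map $\iota$ is a basis of $V_0(\Sph)$, and $\alpha_1\iota$ is a basis of $V_{-1}(\Sph)$, where $\alpha_1\in\pi_{2p-3}\Sph$ has order $p$.
\item[(V2)] (Thompson \cite{Tho}) For $l$ odd, $V_k(S^l)=0$ unless $k-l\equiv0,-1,-2\pmod q$.
\end{itemize}

For a space $X$ with a map to $B\pi$, let $C(X)$ be the $\Sph[\pi]$-module $\Sip\widetilde X$, where $\widetilde X$ is the induced $\pi$-cover. For a pair, $C(X,X')$ is the cofiber of $C(X')\to C(X)$.

\begin{lemma}\label{gap}
If $d<k<q-d-1$, then $V_k(\Aut C(M))=0$.
\end{lemma}

\begin{proof}
The manifold $M$ has a handle decomposition \cite{KS}, so $C(M)$ is built from finitely many free cells of dimensions $0,\dots,d$. The spectrum $\End C(M)$ therefore has a finite filtration whose quotients are sums of copies of $\Sigma^s\Sph$ with $|s|\leq d$. Since $V_k$ commutes with sums, (V1) gives $V_k(\End C(M))=0$. The identity component of $\Aut C(M)$ is a component of $\Omega^\infty\End C(M)$, and all those components are equivalent.
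\end{proof}

\subsection{Constructing the Trace Invariants}\label{trace}

We write $K(R)$ for the $K$-theory of perfect modules over a ring spectrum $R$, so that $K(\Sph[\pi])=A(B\pi)$. Let $\Wh$ be the cofiber of the assembly map $B\pi_+\wedge K(\Sph)\to K(\Sph[\pi])$.

A family of perfect $R$-modules over a space $X$, together with an automorphism $A$, gives a map $X\times S^1\to\Omega^\infty K(R)$. Subtracting the map pulled back from $X$ gives a class
\[[A]:\Sigma\Sip X\to K(R).\]
It is additive in cofiber sequences, and it vanishes when $A$ is the identity.

The trace lifts to a natural map $K(R)\to\THH(R)^{h\T}$, and $\THH(\Sph[\pi])\simeq\Sip\Lambda B\pi$ as $\T$-spectra \cite{BHM,NS}. A conjugacy class $c$ of $\pi$ determines a $\T$-map $\Sip\Lambda B\pi\to\Sph$, which projects to the component $c$ and then collapses it to a point.

For $0\leq k\leq p-2$, the standard generator of $H_{2k}(B\T)$ is represented by a unique $p$-local stable map $b_k:S^{2k}\to\Sip\CP^k$. The $b_k$ split $\Sip\CP^{p-2}$ as a $p$-local sum of spheres, because the first $p$-torsion in $\pi_*\Sph$ has degree $2p-3$.

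\begin{defn}\label{chi}
Fix $0\leq r\leq p-2$. Let $\chi_c$ be the composite
\[K(\Sph[\pi])\to(\Sip\Lambda B\pi)^{h\T}\to\Sph^{h\T}=F(B\T_+,\Sph)\xrightarrow{\,b_r^*\,}\Sigma^{-2r}\Sph_{(p)}.\]
\end{defn}

By naturality, the trace of the assembly map factors through $(\Sip B\pi)^{h\T}$, where $B\pi$ is the space of constant loops. So $\chi_c$ factors through $\Wh$ when $c\neq1$. We choose such a factorization and keep the name $\chi_c$.

\subsection{Parametrized Torsion}\label{torsion}

Let $N$ and $N'$ be bundles of compact topological manifolds of the same dimension over a finite complex $X$, and let $N'\to B\pi$ be a reference map. Dwyer, Weiss, and Williams \cite{DWW} lift the $A$-theory Euler characteristic of each bundle through assembly. A fiber homotopy equivalence $f:N\to N'$ gives a path between the two Euler characteristics. The resulting difference of the two lifts is Steimle's parametrized Whitehead torsion \cite{Ste}. Pushing it forward to $B\pi$, we obtain
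\[\tau(f):\Sigma\Sip X\to\Wh.\]
It has the following properties.
\begin{itemize}
\item[(W1)] It is natural in $X$, depends only on the fiber homotopy class of $f$, and vanishes for isomorphisms of bundles. Moreover $\tau(f'f)=\tau(f')+\tau(f)$.
\item[(W2)] Suppose that $N=N_1\cup_{N_0}N_2$ and $N'=N'_1\cup_{N'_0}N'_2$ are split along subbundles of codimension one, and that $f$ restricts to fiber homotopy equivalences $f_k:N_k\to N'_k$. Then $\tau(f)=\tau(f_1)+\tau(f_2)-\tau(f_0)$.
\item[(W3)] Suppose that $N=N'$, and that $f$ preserves the reference map up to a given homotopy. Then, up to a universal sign, $\tau(f)$ is the image of $[f_*]$, where $f_*$ is the induced automorphism of the family $C(N_x)$.
\end{itemize}
For (W1) and (W2), see \cite[Theorem 1.1 and \S\S4--5]{Ste}. Property (W3) is immediate from the definition: in this case the two lifts differ by the loop of Euler characteristics which $f_*$ defines.

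\subsection{Cyclic Matrices and the Main Theorem}\label{cyclic}

Fix an integer $j$ with $2\leq2j\leq p-3$, and set
\[r=p-2-j,\qquad m=2q,\qquad n=pm+2j,\qquad P=P^m.\]
This is the value of $r$ we use in Definition \ref{chi}.

Let $\Gamma=\Z/p$ act on $P^\Gamma$ by permuting the factors. Let $E$ be the $2j$-skeleton of the standard model of $E\Gamma$, which has one free orbit of cells in each dimension. Put
\[B=E\times_\Gamma P^\Gamma,\qquad Y=E_+\wedge_\Gamma P^{\wedge p}.\]
Thus $Y$ is obtained from $B$ by collapsing the subspace $B_0$ on which some coordinate $y_i\in P$ is the base point. The splitting $\Sip P=\Sph\vee\Si P$ gives a stable section $\Si Y\to\Sip B$.

The cells of $Y$, apart from the base point, have dimensions from $pm-p$ to $n$, and $H^n(Y;\Z)=\Z/p$. Since $n-(pm-p)\leq2p-3$, the stable mod $p$ Hurewicz map of $Y$ is onto in degree $n$. This degree is in the range of the Freudenthal theorem. We can therefore fix a map of spaces
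\[z:P^n\to Y\]
which induces an isomorphism on $H^n(-;\Z)$.

Given a map $w$ from $\Sigma\Sip B$ to $K(\Sph[\pi])$, consider the composite
\[\Sigma\Si P^n\xrightarrow{\,z\,}\Sigma\Si Y\to\Sigma\Sip B\xrightarrow{\,\chi_cw\,}\Sigma^{-2r}\Sph_{(p)}.\]
As $n+1+2r\equiv-1\pmod q$, it defines an element $\langle w\rangle_c\in V_{-1}(\Sph)=\F$.

\begin{defn}
Let $a:\Si P\to\Sph$ be a map, $h\in\pi$, and $\epsilon=\pm1$. The \emph{cyclic matrix} $A(a,h,\epsilon)$ is the $\Gamma$-equivariant family of automorphisms of $\Sph[\pi]^\Gamma$, parametrized by $y\in P^\Gamma$, which is given on basis elements by
\[e_i\mapsto e_i+a(y_i)\,h\,e_{i+\epsilon}.\]
We regard it as an automorphism of the associated family of modules over $B$. We write $\kappa(a)\in\widetilde{KU}{}^0(P)=\F$ for the pullback of the unit along $a$.
\end{defn}

The remaining sections prove the next two statements.

\begin{prop}[Realization]\label{realize}
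For each $g\in\pi$ there is an $M$-bundle $M_g\to Y$ with structure group $\cA$, and a fiber homotopy equivalence $f_g:M_g\to Y\times M$ which is the identity over the base point. The pullback of $\tau(f_g\times I)$ to $B$ is the image of
\[\pm[A(a,g,1)]\pm[A(a',g^{-1},-1)].\]
Here $\kappa(a)\neq0$. The maps $a$, $a'$ and the signs depend only on $d$, on $p$, and on whether $g$ preserves orientation. In particular, they do not depend on $j$.
\end{prop}

\begin{prop}[Detection]\label{detect}
There are units $\lambda_j$, $\delta_1$, $\delta_{-1}$ of $\F$, with $\delta_{\pm1}$ independent of $j$, such that
\[\big\langle[A(a,h,\epsilon)]\big\rangle_c=
\begin{cases}\lambda_j\,\delta_\epsilon\,\epsilon^j\,\kappa(a)&\text{if }h^p\in c,\\0&\text{otherwise.}\end{cases}\]
\end{prop}

Granting them, we obtain our main result.

\begin{thm}\label{main}
Suppose that $g^p\neq1$ for some $g\in\pi$, and let $k$ be an integer with $d<2k\leq p-5$. Then $V_{2j}(B\cA)\neq0$ for at least one $j\in\{k,k+1\}$. If the $p$-th powers in $\pi$ lie in infinitely many conjugacy classes, then at least one of these two vector spaces is infinite dimensional.
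\end{thm}

\begin{proof}
Let $j\in\{k,k+1\}$, so that $2j\leq p-3$ and $d<2j<q-d-1$. The bundle $z^*M_g$ defines $x_g\in V_{2j}(B\cA)$. It suffices to detect these classes after mapping to $B\Homeo(M)$.

Let $G(M)$ be the monoid of all self-homotopy equivalences of the space $M$, and let $\mathcal S$ be the homotopy fiber of $B\Homeo(M)\to BG(M)$. There is an exact sequence
\[V_{2j}(G(M))\to V_{2j}(\mathcal S)\to V_{2j}(B\Homeo(M)),\]
and $f_g$ determines a lift $\tilde x_g\in V_{2j}(\mathcal S)$ of $x_g$.

A map from a Moore space to $\mathcal S$ is an $M$-bundle with a fiber homotopy trivialization $f$. For $c\neq1$, assign to it the reduced part of $\chi_c\tau(f\times I)$. By naturality in the base, this is additive and commutes with $v$. It thus defines a homomorphism
\[t_c:V_{2j}(\mathcal S)\to V_{-1}(\Sph)=\F.\]
By (W3), its restriction to $V_{2j}(G(M))$ factors through $V_{2j}(\Aut C(M))$, which is zero by Lemma \ref{gap}. Consequently, any linear relation among the $x_g$ also holds among the $t_c(\tilde x_g)$.

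Let $\mathbf 1_c$ be the characteristic function of $c$. The two propositions give
\[t_c(\tilde x_g)=u\big(\mathbf 1_c(g^p)+(-1)^j\mu\,\mathbf 1_c(g^{-p})\big),\]
where $u$ is a unit, and $\mu\in\F$ depends only on $d$, $p$, and the orientation character of $g$. As $p$ is odd, we can choose $j\in\{k,k+1\}$ with $1+(-1)^j\mu\neq0$. Taking $c$ to be the class of $g^p$, we get $t_c(\tilde x_g)\neq0$, whether or not $g^p$ is conjugate to its inverse. Hence $x_g\neq0$.

Under the second hypothesis, choose infinitely many $g$ with the same orientation character, such that the elements $g^p$ are non-trivial and no one of them is conjugate to another or to the inverse of another. The same $j$ works for all of them, and the formula shows that the $x_g$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Suppose that the total homology of $\cA_0$ is finitely generated. By the theorems of Hopf and Serre \cite{Ser}, there is a map from a finite product of odd spheres $\prod_sS^{l_s}$ to $\cA_0$ which is a rational equivalence, and hence a $p$-local equivalence for all large $p$. Choose $k$ with $2k$ greater than $d$ and every $l_s+1$. Then choose such a prime $p\geq2k+5$ for which $\pi$ has a non-trivial $p$-th power. By (V2),
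\[V_{2j}(B\cA)=V_{2j-1}(\cA_0)=0\qquad\text{for }j=k,\,k+1.\]
This contradicts Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infgen}]
Since $p\geq d+7$, there is a $k$ as in Theorem \ref{main}. The linearly independent classes in its proof are all represented in the single degree $n$. So $\pi_{n+sq}(B\cA;\Z/p)$ is infinite for every $s\geq0$. By the universal coefficient sequence, one of $\pi_{n+sq-1}\cA$ and $\pi_{n+sq-2}\cA$ is infinitely generated.
\end{proof}

\section{Construction of the Bundles}

We work near a loop representing $g$. The loop can be pushed into the union of the $0$- and $1$-handles of $M$, which is smoothable \cite{KS}. So it has a neighborhood $U\subset\operatorname{int}M$ which is a linear disc bundle over $\R/\Z$. If $M$ is smooth, we take $U$ to be a smooth tubular neighborhood. Up to rounding corners, $U=U_0\times D^3$ for a disc bundle $U_0$. Let $\widetilde U\to U$ be the cover pulled back from $\R/p\Z$, with deck group $\Gamma$.

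\subsection{A Cycle of Handles}\label{handles}

The generator of the $p$-torsion of $\pi_{2p}S^3$ extends to a map $P^{q+3}\to S^3$ which is non-zero in $K$-theory \cite[\S12]{Ada}. Composing with $v:P^{m+3}\to P^{q+3}$ and taking the adjoint gives a based map $P\to\Omega^3S^3$. We represent it by a continuous family of smooth maps
\[\omega_y:D^3\to S^3\qquad(y\in P)\]
which equal $1\in S^3$ near $\partial D^3$, with $\omega_*\equiv1$.

Attach trivial $3$-handles to the top of $\widetilde U\times I$, equivariantly, one near each point $i\in\Gamma\subset\R/p\Z$. The new upper boundary $N$ is the connected sum of $\widetilde U$ with $p$ copies of $S^3\times S^{d-3}$. The $i$-th handle meets the $i$-th summand in $\Delta\times S^{d-3}$, for a small disc $\Delta\subset S^3$ not containing $1$. In that summand, choose a sphere $S_i=S^3\times\mathrm{pt}$, and a disjoint region
\[R_i=S^3\times D^3\times D^{d-6}\]
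which is the product of $S^3$ with a small box in $S^{d-3}$. All choices are made equivariantly.

Since $d-3\geq4$, there is a $3$-sphere $T_i\subset\{1\}\times S^{d-3}$ which bounds a small $4$-disc and meets $R_i$ exactly in $\{1\}\times D^3\times\{0\}$. For example, take the rounded boundary of $2D^3\times[0,2]$. Join $S_i$ to $T_{i+1}$ by a thin tube along an arc lying over $[i,i+1]$. By general position we may assume that the arcs are disjoint, and that their interiors avoid the handles and all the spheres and regions just chosen.

The resulting sphere is isotopic to $S_i$, so it extends to an embedding
\[\varphi_i:S^3\times D^{d-3}\to N.\]
We make these embeddings thin. Then their images are disjoint, $\varphi_i$ meets the $3$-handles only in a standard piece of the $i$-th one, and $\varphi_i$ meets $\partial R_{i+1}$ only over $\partial D^3$.

For $y\in P$, define $\varphi_{i,y}$ by composing the part of $\varphi_i$ which lands in $R_{i+1}$ with the diffeomorphism
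\[(x,s,t)\mapsto(\omega_y(s)\,x,\ s,\ t)\]
of $R_{i+1}$. Here we use the group structure of $S^3$. This is again a smooth embedding. No other attaching map enters $R_{i+1}$, so for every $y=(y_i)\in P^\Gamma$ the embeddings $\varphi_{i,y_i}$ have disjoint images. Attach $4$-handles along them, and call the result $\widetilde W_y$.

We obtain a $\Gamma$-equivariant smooth bundle of cobordisms on $\widetilde U$ over $P^\Gamma$, which is a product near $\partial\widetilde U$. At the base point the handles cancel. Since $P^\Gamma$ is connected, every fiber is a trivial $h$-cobordism.

\begin{lemma}\label{broken}
Over the subspace of $P^\Gamma$ where some $y_i=*$, the bundle $\widetilde W$ has an equivariant trivialization relative to $\widetilde U\times0\cup\partial\widetilde U\times I$.
\end{lemma}

\begin{proof}
The handle decompositions give an equivariant family of gradient-like vector fields $\xi_y$, vertical near $\partial\widetilde U\times I$. They have zeros $x_i$ of index $3$ and $x_i'$ of index $4$. There is one transverse trajectory $\gamma_i$ from $x_i$ to $x_i'$. A neighborhood of its closure is independent of $y$, and we take $\xi_y$ to have there the standard form of \cite[5.5]{Mi}. Any other trajectory from some $x_k$ to some $x_i'$ requires
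\begin{equation}\label{step}
k=i+1\quad\text{and}\quad y_i\neq*.
\end{equation}

Choose small disjoint open neighborhoods $O_i$ of the $\bar\gamma_i$, permuted by $\Gamma$. We claim that there are smaller closed neighborhoods $O_i'$ with the following property, for all $y$: if a trajectory of $\xi_y$ starts in $O_k'$, leaves $O_k$, and later meets $O_i'$, then \eqref{step} holds.

Otherwise, as the $O_i'$ shrink, there is a sequence of counterexamples with $k$ and $i$ fixed. By compactness, a subsequence converges to a broken trajectory of some $\xi_y$ which runs from $\bar\gamma_k$ to $\bar\gamma_i$ and leaves $O_k$. There are only two critical levels, so it contains a trajectory from $x_k$ to $x_i'$ other than $\gamma_k$. Thus the limit $y$ satisfies \eqref{step}. This is an open condition on $y$, which is a contradiction.

Now apply the local step in the proof of the cancellation theorem \cite[Theorem 5.4]{Mi}. It changes the field inside $O_i'$ so that it has no zeros in $O_i$, and so that every trajectory through $O_i$ leaves $O_i$ in both time directions. We make this change for all $i$, equivariantly and independently of $y$.

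Between visits to the sets $O_i'$, a trajectory of the new field is a trajectory of $\xi_y$. By the claim, once it has left $O_k$ after a visit to $O_k'$, its next visit can only be to $O'_{k-1}$, and only if $y_{k-1}\neq*$. If some $y_i=*$, this cannot happen $p$ times in succession. Hence every trajectory runs from the bottom of $\widetilde W_y$ to the top. The flow, with time rescaled, gives the trivialization.
\end{proof}

\subsection{Placing the Cycle in the Manifold}

The manifold $M$ need not have any symmetry. The next lemma allows us to use the action of $\Gamma$ nonetheless.

\begin{lemma}\label{cable}
There is a continuous family of smooth embeddings $\eta_e:\widetilde U\to\operatorname{int}U$, for $e\in E$, which cover $\R/p\Z\to\R/\Z$ and satisfy $\eta_{\gamma e}\circ\gamma=\eta_e$ for $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Let $\Conf$ be the simply connected space of injections $\Gamma\to\R^3$. For $i\in\Gamma$, forgetting the $i$-th point and inserting it again far from the others defines an idempotent of $\pi_k\Conf$. These idempotents commute. They split $\pi_k\Conf$ into summands indexed by the subsets of $\Gamma$, and $\Gamma$ permutes these summands.

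The summand for the empty set is zero. The summand for $\Gamma$ consists of the classes which vanish when any one point is forgotten. The fibration which forgets one point has a section, so this summand is contained in $\pi_k(\bigvee_{p-1}S^2)$, and its elements vanish when any one sphere is collapsed. By the Hilton--Milnor theorem, such elements come from Whitehead products involving all $p-1$ spheres. So this summand is zero for $k<p$.

As $\Gamma$ acts freely on all other subsets, $\pi_k\Conf$ is induced from the trivial group for $k<p$. Thus $H^{k+1}(\Gamma;\pi_k\Conf)=0$ in this range. By obstruction theory, the $p$-skeleton of $E\Gamma$ maps equivariantly to $\Conf$. Hence so does every free $\Gamma$-complex of dimension at most $p$.

Apply this to $E\times_\Gamma(\R/p\Z)$, which has dimension $2j+1$, with $\Gamma$ acting on the second factor. We obtain $F:E\times_\Gamma(\R/p\Z)\to\R^3$ such that the points $F(e,s+i)$, for $i\in\Gamma$, are always distinct. We may take $F$ to be small, and smooth in $s$. For $(u,x)\in\widetilde U_0\times D^3$ over $s$, let $\bar u$ be the image of $u$ in $U_0$, and put
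\[\eta_e(u,x)=\big(\tfrac12\bar u,\ F(e,s)+\varepsilon x\big).\]
For small $\varepsilon>0$, these are the required embeddings.
\end{proof}

We can now define a bundle $W\to B$ of $h$-cobordisms on $M$ by
\[W_{[e,y]}=\big((M\smallsetminus\operatorname{int}\eta_e\widetilde U)\times I\big)\cup\widetilde W_y.\]
Its structure group is the smooth pseudoisotopy group of $U$. By Lemma \ref{broken} it is trivialized over $B_0$, so it descends to $Y$.

Let $M_g\to Y$ be the bundle of upper boundaries. Its structure group is $\Diff_\partial(U)$, which maps to $\cA$. Let $f_g$ be the inclusion of the upper boundary followed by a fiberwise retraction to $M$. We take the retraction to be the projection over the base point.

\section{Torsion}

We first express the torsion of a bundle with handles of two adjacent indices by its incidence matrix. We then apply this to $W$ from each end.

Consider any bundle $W\to X$ of $(d+1)$-dimensional $h$-cobordisms, with a reference map inducing an isomorphism on $\pi_1$ of each fiber. Let $Z$ be a collar on one end. Suppose that, for a finite covering $\widetilde X\to X$ and some $3\leq l\leq d-3$,
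\[W_1=Z\cup_\alpha(\widetilde X\times D^l\times D^{d+1-l}),\qquad
W=W_1\cup_\beta(\widetilde X\times D^{l+1}\times D^{d-l}).\]
Suppose also that $\beta$ sends a fixed marked point of each attaching region into the lower handle with the same label in $\widetilde X$. This identifies the $\pi$-covers of the two handles. The boundary map $C(W,W_1)\to\Sigma C(W_1,Z)$ then becomes $\Sigma^{l+1}A$, for an automorphism $A$ of the family $C(\widetilde X_x)$.

\begin{lemma}\label{twoindex}
The torsion of $Z\to W$ is the image of $\pm[A]$, with a sign depending only on $l$.
\end{lemma}

\begin{proof}
A small $d$-disc in $S^{l-1}\times D^{d+1-l}$ gives, through $\alpha$, a family of parametrized discs in the free end of $Z$. Attach a standard cancelling pair of handles in each of them. This gives $Z\subset W_1^0\subset W^0$, with attaching maps $\alpha^0$ and $\beta^0$. The inclusion $Z\to W^0$ is fiber homotopic to an isomorphism of bundles.

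The maps $\alpha^0$ and $\alpha$ are fiber homotopic within the lower handles of $W$. Since $Z\to W$ is a fiber homotopy equivalence, this homotopy can be deformed into $Z$ relative to its ends. Homotopy extension now gives a fiber homotopy equivalence $h:W_1^0\to W_1$ which is the identity on the handles and is homotopic to the identity on $Z$. By (W1) and (W2), $\tau(h)=0$. On the modules $C(-,Z)=\Sigma^lC(\widetilde X_x)$, the map $h$ induces the identity.

Fiberwise, $W_1^0$ is equivalent to $Z$ with an $l$-sphere wedged on at the center of each disc, and $\beta^0$ is homotopic to the inclusion of these spheres. Join the marked point of $\beta$ to the center of the disc by a path in the lower handle. There is then a fiberwise map $u:W_1^0\to W_1$ which is the inclusion on $Z$ and is given by $\beta$ on the spheres. It induces $\Sigma^lA$ on $C(-,Z)$ and an isomorphism on $\pi_1$, so it is a fiber homotopy equivalence.

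After a homotopy, $u\beta^0=\beta$. Then $u$ extends by the identity on the upper handles to $\bar u:W^0\to W$. Using (W1) and (W2),
\[\tau(Z\to W)=\tau(\bar u)=\tau(u)=\tau(h^{-1}u).\]
Up to homotopy, the self-equivalence $h^{-1}u$ is the identity on $Z$ and induces $\Sigma^lA$ on $C(W_1^0,Z)$. The lemma follows from (W3) and the additivity of $[-]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
Return to the bundle $W\to B$ of Section 3. Let $Z$ and $Z'$ be collars on its lower and upper ends. Over $B$,
\[\tau(f_g\times I)=\tau(Z'\to W)-\tau(Z\to W).\]
Lemma \ref{twoindex} applies to $Z$ with $l=3$. It applies to $Z'$ with $l=d-3$, using the dual handles. In both cases the marked point is the point where $S_i$ meets the $i$-th belt sphere.

To identify the matrices, extend $\widetilde U\to\R/p\Z$ equivariantly over $\widetilde W_y$. Send the $i$-th $3$-handle and the $i$-th summand of $N$ to $i$, and send the $i$-th $4$-handle into $[i,i+1]$. Choose $M\to B\pi$ so that its restriction to $U$ factors through the loop $g:\R/\Z\to B\pi$. Since $\eta_e$ covers $\R/p\Z\to\R/\Z$, these maps combine to a reference map on $W$. The family $C(\widetilde X_x)$ is then the one associated to the permutation module $\Sph[\pi]^\Gamma$.

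The $i$-th column of the first matrix is found by collapsing the attaching sphere $\varphi_{i,y_i}$ onto the cores of the $3$-handles. This sphere runs once over the $i$-th handle, independently of $y$. It runs over the $(i+1)$-st handle by the map $\omega_{y_i}$, after traversing the loop $g$, and it meets no other handle. With suitable orientations, the matrix is therefore $A(a,g,1)$, where $a$ is the stabilization of $\omega$ up to sign. By the choice of $\omega$, we have $\kappa(a)\neq0$.

For the dual matrix, we collapse the $(i+1)$-st belt sphere onto the tubes $\varphi_{k,y_k}$ and project to their normal discs. It meets tube $i+1$ in a single normal disc, independently of $y$. Its intersection with tube $i$ lies in $R_{i+1}$, depends only on $y_i$, and is empty when $y_i=*$. It meets no other tube. So, with suitable orientations, the dual matrix is
\[e_{i+1}\mapsto e_{i+1}+a'(y_i)\,g^{-1}e_i\]
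for some $a':\Si P\to\Sph$, which by equivariance is the same for all $i$. After shifting the labels of the basis, this is $A(a',g^{-1},-1)$.

Both $a$ and $a'$ were read off from the family $\widetilde W$. That family depends only on $p$ and on the disc bundle $U$, which is determined by $d$ and the orientation character of $g$.
\end{proof}

\section{Detection}

In this section we omit $\Si$ from the notation for pointed spaces. Let $\Nm:\Sigma X_{h\T}\to X^{h\T}$ be the norm map of a $\T$-spectrum $X$ \cite[\S I.4]{NS}. Write
\[D=(P^{\wedge p})_{hC_p}.\]
The pinch map $P\to S^m$ induces a map from $D$ to a Thom spectrum over $BC_p$. Let $\Theta\in H^{pm}(D;\Z)$ be the pullback of the Thom class. Let $L$ be the universal line bundle on $B\T$, and let $x$ be its first Chern class. We use the same letters for their restrictions to $BC_p$. Finally, a map $a:P\to\Sph$ induces
\[\psi_a:D\xrightarrow{\,a^{\wedge p}\,}\Sip BC_p\to\Sip B\T.\]

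The trace of a cyclic matrix has the following description. We use it first, and prove it at the end of the section.

\begin{lemma}\label{universal}
For $\epsilon=\pm1$ there is a stable map $\phi_\epsilon:Y\to D$ with the following properties.
\begin{itemize}
\item[a)] The restriction of $\chi_c[A(a,h,\epsilon)]$ to $\Sigma Y$ is $b_r^*\circ\Nm\circ\Sigma(\psi_a\phi_\epsilon)$ if $h^p\in c$, and is zero otherwise.
\item[b)] There are a generator $\nu$ of $H^n(Y;\Z)$, and units $\delta_{\pm1}\in\F$ independent of $j$, such that $\phi_\epsilon^*(\Theta x^j)=\delta_\epsilon\,\epsilon^j\,\nu$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{detect}]
By part a), we may assume $h^p\in c$. Consider
\[w=\psi_a\phi_\epsilon z:P^n\to\Sip B\T.\]
The bottom cell of $P^{\wedge p}$ has dimension $pm-p$. So $\phi_\epsilon z$ factors through the part of $D$ over the $(p+2j)$-skeleton of $BC_p$. Since $p+2j\leq2p-3$, the map $w$ factors through $\Sip\CP^{p-2}$, which is $p$-locally $\bigvee_{k=0}^{p-2}S^{2k}$. By (V1), only the summand $S^{2j}$ contributes to $V_{2j}$. Hence
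\[w=\rho\,b_j\iota\quad\text{in }V_{2j}(\Sip B\T)\]
for some $\rho\in\F$.

To find $\rho$, pull back $(L-1)^j\in KU^0(B\T)$ to the Moore space. Since $v$ is a $K$-theory equivalence, this defines a homomorphism $V_{2j}(\Sip B\T)\to\F$. It is non-zero on $b_j\iota$, because $(L-1)^j$ has leading term $x^j$ in the skeletal filtration.

The unit $\Sph\to KU$ is a map of commutative ring spectra. Therefore $\psi_a^*(L-1)^j$ is the product of $(L-1)^j$ with the equivariant $p$-th external power of $a^*(1)$. The class $a^*(1)$ is pulled back from $k$ times the Bott class of $S^m$, where $k$ is an integer lifting $\kappa(a)$. Its external power is thus pulled back from the Thom spectrum, where its leading term is $k^p$ times the Thom class. So $\psi_a^*(L-1)^j$ has filtration at least $n$, with leading term $k^p\Theta x^j$.

Now $z^*$ is an isomorphism on $H^n$, and $\widetilde{KU}{}^0(P^n)=H^n(P^n;\Z)$. Since $k^p\equiv k\pmod p$, part b) shows that $\rho$ is $\delta_\epsilon\epsilon^j\kappa(a)$ times a unit independent of $a$, $h$, and $\epsilon$.

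It remains to evaluate $b_r^*\circ\Nm\circ\Sigma b_j\in\pi_{2p-3}\Sph_{(p)}$. The norm $\Sigma\Sip B\T\to F(B\T_+,\Sph)$ is adjoint to the map
\[\Sigma\Sip(B\T\times B\T)\to\Sph\]
given by the circle transfer of the diagonal $B\T\to B\T\times B\T$, followed by the collapse to a point. The diagonal is the circle bundle classified by the difference map $B\T\times B\T\to B\T$. So the displayed map is the difference map followed by the universal circle transfer $\Sigma\Sip B\T\to\Sph$.

The difference map takes $b_j\wedge b_r$ to $\pm\binom{p-2}{j}b_{p-2}$, and this coefficient is a unit. The universal transfer is the connecting map for the bottom cell of the Thom spectrum $\CP^\infty_{-1}$. There $\mathcal P^1x^{-1}=-x^{p-2}$, so the transfer takes $b_{p-2}$ to a unit multiple of $\alpha_1$. Thus $\langle[A(a,h,\epsilon)]\rangle_c$ is $\rho\,\alpha_1\iota$ times a unit depending only on $j$ and $p$. This proves the proposition.
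\end{proof}

\begin{proof}[Proof of Lemma \ref{universal}]
We pass to a universal example. Let $R$ be the free associative ring spectrum on $\bigvee_{i\in\Gamma}P$, with generators $x_i:P\to R$, and let $\Gamma$ permute the generators. The formula
\[Ae_i=e_i+x_i(y_i)\,e_{i+\epsilon}\]
defines an equivariant family of automorphisms of $R^\Gamma$, and hence a $\Gamma$-map $\Sigma\Sip P^\Gamma\to K(R)$. The ring map $R\to\Sph[\pi]$ which sends every $x_i$ to $ah$ is $\Gamma$-invariant. Composing with it and taking orbits over $E$ gives $[A(a,h,\epsilon)]$. So we must study the $\Gamma$-map
\[\Sigma P^{\wedge p}\to K(R)\to\THH(R)^{h\T}.\]

For a $\T$-spectrum $X$, put $X^{(r)}=F(S^{2r+1}_+,X)^{h\T}$. This is built from $X,\Sigma^{-2}X,\dots,\Sigma^{-2r}X$. So the construction commutes with sums and lowers connectivity by at most $2r$. The map $b_r^*$ factors through $\Sph^{(r)}=F(\CP^r_+,\Sph)$. It therefore suffices to know the induced $\Gamma$-map
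\begin{equation}\label{truncated}
E_+\wedge\Sigma P^{\wedge p}\to\THH(R)^{(r)}.
\end{equation}

Sorting the cyclic bar construction by words gives the standard splitting of $\T$-spectra
\[\THH(R)=\Sph\vee\bigvee_{k\geq1}\T_+\wedge_{C_k}\Big(\bigvee_{i\in\Gamma}P\Big)^{\wedge k},\]
which is natural in the generators. It refines to a splitting by the weight $(k_i)_{i\in\Gamma}$, where $k_i$ counts the occurrences of $x_i$. We show that only the weight $(1,\dots,1)$ contributes to \eqref{truncated}.

First consider the weights with $\sum k_i>p$. Their part of the target has no homotopy below degree $(p+1)(m-1)-2r$. The source is built from free $\Gamma$-cells of dimension at most $n+1$. Since
\[(p+1)(m-1)-2r-(n+1)=p-2>0,\]
this component is equivariantly null.

Next consider a weight other than $(1,\dots,1)$ with $\sum k_i\leq p$. Some $k_i$ is zero, so the projection to this weight factors through the ring map which kills $x_i$. After that base change, the family does not depend on $y_i$, and its class vanishes on the summand $\Sigma P^{\wedge p}$. The non-zero weights of this kind form a finite free $\Gamma$-set, so their component is also equivariantly null. For the zero weight, kill all the $x_i$ at once. This is equivariant and turns $A$ into the identity.

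Let $X$ be the summand of weight $(1,\dots,1)$. It is a sum of copies of $\T_+\wedge P^{\wedge p}$, one for each cyclic ordering $o$ of $\Gamma$. Its norm map is therefore an equivalence. So the component of the trace in $X^{h\T}$ is $\Nm\circ\Sigma\theta$, for a $\Gamma$-map
\[\theta:P^{\wedge p}\to X_{h\T}=\bigvee_oP^{\wedge p}\]
which does not depend on $j$. Identifying all the generators gives a $\Gamma$-invariant map $X\to\T_+\wedge_{C_p}P^{\wedge p}$. We define
\[\phi_\epsilon:Y\xrightarrow{\,\theta\,}E_+\wedge_\Gamma X_{h\T}\to D.\]

The map $R\to\Sph[\pi]$ factors through the free ring spectrum on one copy of $P$, and then, by $a$, through the free ring spectrum $\Sph[t]$ on $\Sph$, with $t\mapsto h$. In weight $p$, the map induced by $a$ is
\[\T_+\wedge_{C_p}a^{\wedge p}:\T_+\wedge_{C_p}P^{\wedge p}\to\Sip(\T/C_p).\]
Its target maps to the component of $h^p$ in $\Sip\Lambda B\pi$. Naturality of the norm now gives a).

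For b), we compute $\theta$ on the top class of $H_*(P^{\wedge p};\F)$. The composite $\Sigma X_{h\T}\to X^{h\T}\to X$ is the circle transfer, which takes the top class of each summand to the corresponding top class. So it is enough to compute the non-equivariant trace.

On homology, the trace of a family of automorphisms is the Dennis trace, represented by the Hochschild cycle $\tr(A^{-1}\otimes A)$ for the tensor algebra $H_*(R;\F)$. Write $A=1+J$, and let $\bar x_i$ be the image under $x_i$ of the top class of $P$. Evaluating
\[\sum_{s\geq0}(-1)^s\tr(J^s\otimes J)\]
on the top class of $P^\Gamma$ picks out the terms in which each $\bar x_i$ occurs exactly once. The matrix $J$ has a single cycle, of length $p$. So these terms are the $p$ cyclic rotations of one expression
\[\bar x_{i_1}\cdots\bar x_{i_{p-1}}\otimes\bar x_{i_p},\]
in which the indices follow that cycle. Their sum is Connes's operator applied to the cyclic word $\bar x_{i_1}\cdots\bar x_{i_p}$. This is the top class of the summand for the corresponding cyclic ordering $o_\epsilon$. Thus, on top homology, $\theta$ is a unit $\delta_\epsilon$ times the inclusion of that summand. The same holds for its effect on $H^{pm}(-;\Z)$, since these groups are dual to the top mod $p$ homology groups.

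For a $\Gamma$-spectrum $Q$ with no cells above dimension $pm$, there is a natural isomorphism
\[H^n(E_+\wedge_\Gamma Q;\Z)=H^{2j}\big(E/\Gamma;H^{pm}(Q;\Z)\big).\]
To compute $\phi_\epsilon^*$ in degree $n$, we may therefore replace $\theta$ by $\delta_\epsilon$ times the inclusion of the summand $o_\epsilon$, which is $\Gamma$-invariant.

On that summand, the map $(P^{\wedge p})_{h\Gamma}\to D$ is the equivalence given by the isomorphism $\Gamma\cong C_p$ which $o_\epsilon$ determines. It preserves the Thom class, because $m$ is even. The orderings $o_1$ and $o_{-1}$ are opposite, so the two isomorphisms differ by inversion. Hence $x$ pulls back to $\epsilon x_0$, for a fixed generator $x_0$ of $H^2(B\Gamma;\Z)$. Finally, the class $\nu=\Theta x_0^j$ generates $H^n(Y;\Z)=H^{2j}(E/\Gamma;\Z/p)$. This proves b).
\end{proof}

\end{document}
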